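# The Weisfeiler–Leman dimension of finite groups is logarithmic, and group isomorphism is not in Choiceless Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Generator enumeration tests isomorphism of groups of order $N$ in time $N^{\log_pN+O(1)}$, where $p$ is the smallest prime dividing $N$. We show that it is essentially optimal among algorithms that make no arbitrary choices. First, the worst-case Weisfeiler–Leman dimension of groups of order $N=p^e$ is $\Theta(\log_pN)$. Second, for every $\varepsilon>0$, every choiceless algorithm for group isomorphism has worst-case cost at least $N^{(\log N)^{1-\varepsilon}}$ on all large orders $N=p^e$. In particular, group isomorphism is not definable in Choiceless Polynomial Time with counting. Both bounds hold for $p$-groups of class 2 with an elementary abelian normal subgroup of bounded index.

## 1. Introduction

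### Previous results

A group of order $N$ has a generating set of size at most $\log_pN$. Trying all images of such a set tests isomorphism of multiplication tables in time $N^{\log_pN+O(1)}$ [11]. Rosenbaum [12] halved the leading term of the exponent for solvable groups. Sun [14] reached $N^{o(\log N)}$ for groups of class 2. In 2026 Qiao and Zhang gave a polynomial-time algorithm for all groups (see [16]).

Linear algebra and permutation-group computations, the usual tools for beating generator enumeration, make arbitrary choices of bases, pivots and generators. Are such choices necessary? It has been open whether the Weisfeiler–Leman (WL) algorithm in some fixed dimension already decides group isomorphism. The best results in this direction were the following.

- Brachter and Schweitzer [3] defined the WL dimension of a group. They built groups from the Cai–Fürer–Immerman graphs [4], but these groups turned out to be distinguished in dimension 3.
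- Wilson [15] found non-isomorphic groups with the same profiles of $\Theta(\log N)$-generated subgroups. This gives no lower bound for WL.
- Grochow and Levet [9] proved an $\Omega(\log N)$ bound for the much weaker *count-free* WL algorithm, which fails even on abelian groups. See also [5].
- Grochow, Kardeş and Levet [8] proved an $N^{\Omega(\log N)}$ bound for depth-2 circuits.

I know of no earlier superconstant lower bound on the WL dimension of groups. We prove the optimal one, and then extend it to a much stronger model.

### The models

We view a group as a structure with the ternary relation $xy=z$. Let $\mathsf C^k$ be first-order logic with $k$ variables and counting quantifiers $\exists^{\ge j}$. The three versions of WL dimension in [3] agree, up to constant factors, with the least $k$ for which a $\mathsf C^k$-sentence defines the group up to isomorphism. Quantifying over a generating set shows that $k=\log_pN+O(1)$ always suffices.

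A *step of width $k$* consists of $\mathsf C^k$-formulas $\varphi_{\rm dom}(\bar x)$, $\varphi_\approx(\bar x,\bar y)$, and $\varphi_R(\bar x_1,\dots,\bar x_r)$ for each symbol $R$ of a new vocabulary. All the tuples have the same length, and the displayed variables count towards $k$. The step turns a structure into a new one. Its elements are the tuples satisfying $\varphi_{\rm dom}$, taken modulo $\varphi_\approx$, and its relations are given by the $\varphi_R$. We require $\varphi_\approx$ to define a congruence.

A *choiceless algorithm of width $k$* starts from its input and repeatedly applies such steps. Its next action (which step to apply, or to accept, or to reject) may be any function of the $\mathsf C^k$-theories of the structures seen so far. The *cost* of a run is $B^k$, where $B$ is the size of its largest structure. We do not charge for the number of steps or the length of the formulas.

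In this model generator enumeration has cost $N^{\log_pN+O(1)}$. The model also contains Choiceless Polynomial Time with counting (CPT), due to Blass, Gurevich and Shelah [2]. Indeed, by [7], every CPT query is computed by applying an initial interpretation and then iterating a fixed interpretation until a halting sentence holds. All structures have polynomial size, and all formulas are first-order with the equicardinality quantifier. Our formulas may depend on the size of the structure, so they can express equicardinality and transitive closure with boundedly many variables. Hence every CPT query has a choiceless algorithm of polynomial cost.

The input to group isomorphism is a pair $(G,H)$: the disjoint union of the two tables, with a unary predicate marking $G$.

### New results

Let $\mathcal G(p,q)$ be the class of semidirect products $\mathbb F_p^{a}\rtimes\mathbb F_p^{q}$ of nilpotency class 2 and exponent $p$ (exponent 4 if $p=2$).

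**Theorem 1.** *There are absolute constants $\kappa>0$ and $e_0$ with the following property. For every prime $p$ and every $N=p^e$ with $e\ge e_0$, there are non-isomorphic groups $G_0,G_1\in\mathcal G(p,14)$ of order $N$ that satisfy the same $\mathsf C^k$-sentences for all $k\le\kappa\log_pN$. Thus the largest WL dimension of a group of order $p^e$ is $\Theta(e)$.*

**Theorem 2.** *Fix a prime $p$ and $\varepsilon>0$. There is a $q$ such that, for all sufficiently large powers $N$ of $p$, there are non-isomorphic groups $G_0,G_1\in\mathcal G(p,q)$ of order $N$ with the following property. Every choiceless algorithm that answers differently on $(G_0,G_0)$ and $(G_0,G_1)$ has cost greater than*
$$N^{(\log N)^{1-\varepsilon}}$$
*on one of these inputs. In particular, group isomorphism is not in CPT.*

Together with the Qiao–Zhang algorithm, which we do not otherwise use, Theorem 2 places group isomorphism in $\mathrm P\setminus\mathrm{CPT}$.

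### Method and credit

The two groups encode the matrix equation
$$\sum_i[X_i,M_i]=\Xi,\qquad \operatorname{tr}\Xi=1,$$
in the unknowns $X_i$. Taking traces shows that it has no solution. If the $M_i$ expand in the rank metric, it nevertheless has a consistent system of local solutions. This is a linear-algebraic analogue of the construction in [4], and it gives Theorem 1.

For Theorem 2 we add automorphisms whose commutators force everything an algorithm builds to depend only on approximate cocycles. We then prove a nearly linear filling inequality in the rank metric: approximate cocycles are close to exact ones.

The use of supports against choiceless computation goes back to [2, 6, 13]. I also recall a 2026 announcement by OpenAI that CPT does not capture P on general structures, in which commutators force small supports for linear equations on a grid. I have not been able to consult it, and I claim priority neither for that separation nor for this use of commutators. Lemma 11 is a standard submodularity argument (compare [1]), and almost invariant operators are studied in [10]. All proofs below are self-contained.

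## 2. The groups

Let $F=\mathbb F_p$ and $A=F^n$. Fix $M_1,\dots,M_d\in\operatorname{End}(A)$, where $d\ge2$ and $n>d+2$. Put $M_0=1$ and $q=d+2$. Fix $\Xi\in\operatorname{End}(A)$ of trace 1.

Let $\mathcal X=\operatorname{End}(A)^d$. For $X,Y\in\mathcal X$ and $W\in\operatorname{End}(A)$ define
$$\|Y\|=\max_i\operatorname{rk}Y_i,\qquad \langle Y,X\rangle=\sum_i\operatorname{tr}(Y_iX_i),$$
$$\delta W=([M_i,W])_{i=1}^d,\qquad \partial X=\sum_i[X_i,M_i].$$
The pairing is nondegenerate and $\langle\delta W,X\rangle=\operatorname{tr}(W\,\partial X)$. Hence $(\ker\partial)^\perp=\operatorname{im}\delta$. For $a\in A$ write $Xa=(X_1a,\dots,X_da)\in A^d$.

A *module* means a finite $F$-space with $q$ operators $T_0,\dots,T_d,T_*$ such that the product of any two of them, equal or not, is zero. For $c\in\{0,1\}$ define a module $E_c=E^{\rm top}\oplus E^{\rm bot}$, where
$$E^{\rm top}=\{(a;b^0,\dots,b^d):a\in A,\ b^j\in A^d\},\qquad E^{\rm bot}=\{(a;b):a\in A,\ b\in A^d\}.$$
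The operators vanish on $E^{\rm bot}$. They map $E^{\rm top}$ to $E^{\rm bot}$ by
$$T_j(a;b^0,\dots,b^d)=(M_ja;\,b^j),$$
$$T_*(a;b^0,\dots,b^d)=\Big(0;\ \iota\Big(\sum_{i=1}^d(b^i_i-M_ib^0_i)-c\,\Xi a\Big)\Big),$$
where $\iota(u)=(u,0,\dots,0)\in A^d$.

Let $\Pi$ be any further module, the *padding*. For $t\in F^q$ let $T(t)$ be the corresponding linear combination of the operators. Define
$$G_c=(E_c\oplus\Pi)\rtimes F^q,\qquad (v,t)(v',t')=(v+v'+T(t)v',\ t+t').$$
Commutators are central, and $(v,t)^j=(jv+\binom j2T(t)v,\ jt)$. So $G_c\in\mathcal G(p,q)$.

**Lemma 3.** *The modules $E_0\oplus\Pi$ and $E_1\oplus\Pi$ are not isomorphic, and neither are the groups $G_0$ and $G_1$.*

*Proof.* Let $E'$ be the submodule of $E_c\oplus\Pi$ on which both $a$-coordinates vanish, and let $E''=A\oplus A$ be the quotient. Neither depends on $c$. For $c=0$ the extension splits.

Suppose that it splits for $c=1$, and compose a splitting with the projection to $E_1$. The bottom copy of $A$ in $E''$ is the image of $T_0$. It is therefore mapped into $E^{\rm bot}$, by $a\mapsto(a;Xa)$ for some $X\in\mathcal X$. Commuting with the $T_j$ forces the image of $a$ in the top copy to have top component $(a;XM_0a,\dots,XM_da)$. Commuting with $T_*$ then gives $\partial X=\Xi$. This is impossible because $\operatorname{tr}\partial X=0$.

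Put $E=E_1\oplus\Pi$ and write $\hom$ for $\dim\operatorname{Hom}$. Left exactness of Hom gives
$$\hom(E,E)\le\hom(E',E)+\hom(E'',E)<\hom(E',E'\oplus E'')+\hom(E'',E'\oplus E'').$$
The second inequality is strict because the identity of $E''$ does not lift to $E$. So the two modules have endomorphism algebras of different dimensions.

It remains to recover this dimension from the abstract group. If $t\ne0$, then $\operatorname{rk}T(t)\ge n$. To see this, vary the coordinate $b^j_2$ if $t_j\neq0$ for some $j\in\{0,\dots,d\}$, and vary $b^1_1$ otherwise. Conjugating $(v,t)$ by $(w,0)$ gives $(v-T(t)w,t)$. So $(v,t)$ has at least $p^n>p^q$ conjugates if $t\ne0$, and at most $p^q$ if $t=0$.

The subgroup $E_c\oplus\Pi$ is therefore determined by the abstract group. So is the algebra of its endomorphisms that commute with conjugation, and this is the endomorphism algebra of the module. ∎

For $X\in\mathcal X$ define a linear map $\gamma_X$ on $E_c$ by
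$$\gamma_X(a;(b^j)_j)=(a;(b^j+XM_ja)_j),\qquad \gamma_X(a;b)=(a;b+Xa).\tag{1}$$
It commutes with $T_0,\dots,T_d$, and with $T_*$ if $\partial X=0$. Extending it by the identity on $\Pi$ and $F^q$, we obtain an action of the additive group $\ker\partial$ on $G_c$ by automorphisms.

## 3. Local isomorphisms

Fix a subspace $K\subseteq\ker\partial$ and put $Z=K^\perp\supseteq\operatorname{im}\delta$. Identify $K^*$ with $\mathcal X/Z$, and write $[Y]$ for the class of $Y$. Fix a real number $\rho\ge2$. Throughout this section we assume:

> **(H)** Every nonzero $W$ with $\delta W=0$ is invertible. Every $Y\in Z$ with $\|Y\|\le4\rho$ equals $\delta W$ for some $W$ with $\operatorname{rk}W<n/3$.

For such $Y$ the matrix $W$ is unique, and we put $\lambda(Y)=\operatorname{tr}(W\Xi)$. Whenever all three terms are defined,
$$\lambda(Y+Y')=\lambda(Y)+\lambda(Y').\tag{2}$$
Indeed, the corresponding combination $W+W'-W''$ lies in $\ker\delta$ and has rank less than $n$, so it is zero.

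### Charts

Call a subspace $S\le K^*$ *light* if each of its classes has a representative of norm at most $\rho$. Subspaces of light spaces are light. Put
$$\hat S=\{Y:[Y]\in S,\ \|Y\|\le\rho\},$$
and let $S^\perp\le K$ be the annihilator of $S$. A *chart* on a light space $S$ is a function $\tau:\hat S\to F$ such that
$$\tau(Y)+\tau(Y')-\tau(Y'')=\lambda(Y+Y'-Y'')\quad\text{whenever }[Y]+[Y']=[Y''].$$
In particular, $\tau(Y+Y')=\tau(Y)+\tau(Y')$ when all three arguments lie in $\hat S$. Also $\tau=\lambda$ on $\hat S\cap Z$. For $X\in K$, the function $\tau+X:=\tau+\langle\cdot,X\rangle$ is again a chart.

**Lemma 4.** *Every light $S$ has a chart. The group $K$ acts transitively on the charts on $S$, with stabilizer $S^\perp$. A chart on $S$ extends to every light $S'\supseteq S$.*

*Proof.* Choose representatives $\sigma:S\to\hat S$ that commute with multiplication by scalars, and put
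$$\eta(y,y')=\lambda\big(\sigma y+\sigma y'-\sigma(y+y')\big).$$
By (2), both $\eta(y,y')+\eta(y+y',y'')$ and $\eta(y',y'')+\eta(y,y'+y'')$ equal
$$\lambda\big(\sigma y+\sigma y'+\sigma y''-\sigma(y+y'+y'')\big).$$
So $(y,z)+(y',z')=(y+y',\,z+z'+\eta(y,y'))$ makes $S\times F$ an abelian group. It has exponent $p$, because $\eta$ vanishes on pairs from a common line. It therefore has a homomorphism $\psi$ to $F$ with $\psi(0,z)=z$. Define
$$\tau(Y)=\psi([Y],0)+\lambda(Y-\sigma[Y]).$$
The chart identity holds for the representatives chosen by $\sigma$. Replacing them one at a time and using (2) proves it in general.

The difference of two charts depends only on $[Y]$ and is additive. So it equals $\langle\cdot,X\rangle$ for some $X\in K$, which proves the second statement. For the third, take any chart on $S'$ and add an $X$ that corrects its restriction to $S$. ∎

### Atlases

Suppose $K$ acts on a structure $\mathfrak A$ by automorphisms. The *support* $\operatorname{supp}x\le K^*$ of an element or tuple $x$ is the annihilator of its stabilizer. Since $F$ is a prime field, the stabilizer is a subspace and equals $(\operatorname{supp}x)^\perp$. Supports are constant on $K$-orbits. The support of a tuple is the sum of the supports of its entries.

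Let $\mathfrak A^S$ be the substructure induced on the elements with support contained in $S$. These are the fixed points of $S^\perp$. Call $\mathfrak A$ *$k$-light* if every $k$-tuple has light support.

Let $K$ also act on $\mathfrak B$. An *atlas* from $\mathfrak A$ to $\mathfrak B$ assigns an isomorphism $f_\tau:\mathfrak A^S\to\mathfrak B^S$ to every chart $\tau$ on every light $S$, so that:

- **(A1)** $f_{\tau'}$ extends $f_\tau$ whenever $\tau'$ extends $\tau$;
- **(A2)** $f_{\tau+X}=X\circ f_\tau=f_\tau\circ X$ for all $X\in K$.

By (A2), each $f_\tau$ preserves supports.

**Lemma 5.** *There is an atlas from $G_0$ to $G_1$.*

*Proof.* For $a\in A$ and $\xi=(\xi_1,\dots,\xi_d)\in(A^d)^*$, let $a\otimes\xi\in\mathcal X$ have $i$-th entry $u\mapsto\xi_i(u)a$. Then $\|a\otimes\xi\|\le1$ and $\langle a\otimes\xi,X\rangle=\xi(Xa)$.

Let $\tau$ be a chart on $S$, and put
$$A(S)=\{a: Xa=0\text{ for all }X\in S^\perp\}.$$
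For $a\in A(S)$, every $a\otimes\xi$ lies in $\hat S$. By additivity of $\tau$, the formula
$$\xi(X_\tau a)=\tau(a\otimes\xi)$$
defines a linear map $X_\tau:A(S)\to A^d$.

Consider an element of $G_c$ whose top and bottom $a$-coordinates are $a$ and $a'$. It lies in $G_c^S$ exactly when $M_0a,\dots,M_da,a'\in A(S)$. On these elements define $f_\tau$ by formula (1) with $X_\tau$ in place of $X$, leaving the coordinates in $\Pi$ and $F^q$ unchanged. This is a bijection satisfying (A1) and (A2). On the module it is linear and commutes with $T_0,\dots,T_d$.

To show that it carries $T_*$ for $c=0$ to $T_*$ for $c=1$, we need
$$\sum_i\big((X_\tau M_ia)_i-M_i(X_\tau a)_i\big)=\Xi a\qquad\text{if }M_0a,\dots,M_da\in A(S).\tag{3}$$
Apply $\zeta\in A^*$ to the left side, and let $W$ be the map $u\mapsto\zeta(u)a$. The result is a sum of values of $\tau$. The arguments are the tuples having $M_iW$ or $-WM_i$ in position $i$ and zero elsewhere. All their partial sums have norm at most 2, so they lie in $\hat S$. The result is therefore
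$$\tau(\delta W)=\lambda(\delta W)=\operatorname{tr}(W\Xi)=\zeta(\Xi a).$$
This proves (3), so $f_\tau$ is a group isomorphism $G_0^S\to G_1^S$. ∎

**Lemma 6.** *Let $\mathfrak A$ and $\mathfrak B$ be $k$-light and joined by an atlas. For every $\mathsf C^k$-formula $\varphi$, every chart $\tau$ on a light $S$, and every tuple $\bar a$ from $\mathfrak A^S$,*
$$\mathfrak A\models\varphi(\bar a)\iff\mathfrak B\models\varphi(f_\tau\bar a).$$
*In particular, $\mathfrak A$ and $\mathfrak B$ satisfy the same $\mathsf C^k$-sentences.*

*Proof.* Induct on $\varphi$. Atomic formulas and Boolean connectives are immediate.

Let $\varphi=\exists^{\ge j}y\,\psi(\bar x,y)$. We may assume that $\bar a$ has at most $k-1$ entries and, by (A1), that $S=\operatorname{supp}\bar a=\operatorname{supp}f_\tau\bar a$. Let $S'$ be the support of an element of either structure. Then $S+S'$ is light, so $\tau$ extends to a chart $\tau'$ on it.

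The map $f_{\tau'}$ is a bijection between the elements of support exactly $S'$ in the two structures. By induction it matches the witnesses of $\psi(\bar a,y)$ among them with the witnesses of $\psi(f_\tau\bar a,y)$. Summing over $S'$ shows that the numbers of witnesses agree.

For sentences, take $S=0$. ∎

**Lemma 7.** *In the situation of Lemma 6, let $\mathfrak A'$ and $\mathfrak B'$ be obtained by applying the same step of width $k$. Then there is an atlas from $\mathfrak A'$ to $\mathfrak B'$ for the induced actions of $K$.*

*Proof.* Let $\tau$ be a chart on $S$, and let $u\in(\mathfrak A')^S$ be the class of a tuple $\bar a$. Then $\operatorname{supp}u\subseteq\operatorname{supp}\bar a$, and the latter space is light. Choose a chart $\tau'$ on $\operatorname{supp}\bar a$ that agrees with $\tau$ on $\operatorname{supp}u$. By Lemma 6, $f_{\tau'}\bar a$ satisfies $\varphi_{\rm dom}$. Define $f'_\tau(u)$ to be its class.

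Any other choice of chart is $\tau'+X$ with $X\in(\operatorname{supp}u)^\perp$. Then $X\bar a\approx\bar a$, so Lemma 6 gives
$$f_{\tau'+X}\bar a=f_{\tau'}X\bar a\approx f_{\tau'}\bar a.$$
If $\bar b$ is another representative of $u$, use a single chart on the light space $\operatorname{supp}(\bar a,\bar b)$ and apply Lemma 6 to $\varphi_\approx$. So $f'_\tau$ is well defined.

For $X\in K$ we have $X\bar a\approx\bar a$ if and only if $Xf_{\tau'}\bar a\approx f_{\tau'}\bar a$. So $f'_\tau$ preserves supports. The same construction with the maps $f_{\tau'}^{-1}$ now gives an inverse to $f'_\tau$. Conditions (A1) and (A2) follow from the definition.

Finally, let $u_1,\dots,u_r\in(\mathfrak A')^S$ have representatives $\bar a_1,\dots,\bar a_r$, and let $R$ be an $r$-ary symbol. Restrict $\tau$ to $\operatorname{supp}(u_1,\dots,u_r)$ and extend it to the light space $\operatorname{supp}(\bar a_1,\dots,\bar a_r)$. Lemma 6, applied to $\varphi_R$, shows that $f'_\tau$ preserves $R$ and its negation. ∎

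## 4. Proof of Theorem 1

Put $\mu(W)=\min_{z\in F}\operatorname{rk}(W-z)$.

**Lemma 8.** *For every $p$ and $n\ge2$ there are $M_1,\dots,M_{12}$ such that $\|\delta W\|>\mu(W)/8$ for every non-scalar $W$.*

*Proof.* Choose the $M_i$ independently and uniformly at random. Fix $W$ with $\mu(W)=\mu\ge1$.

Over $\overline F$, every eigenspace of $W$ has dimension at most $\max(n-\mu,\,n/2)\le n-\mu/2$. This is because an eigenvalue outside $F$ has a distinct conjugate with an eigenspace of the same dimension. So $W$ has at most $n-\mu/2$ invariant factors, and that many vectors generate $A$ over $F[W]$. Hence the centralizer of $W$ has dimension at most $n(n-\mu/2)$. It follows that $[M_i,W]$ is uniform on a space of dimension at least $n\mu/2$.

There are at most $p^{2nr}$ matrices of rank at most $r$. Therefore
$$\Pr\big[\|\delta W\|\le\mu/8\big]\le\big(p^{\,n\mu/4-n\mu/2}\big)^{12}=p^{-3n\mu}.$$
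Up to adding scalars there are at most $p^{2n\mu}$ such $W$. The total failure probability is at most $\sum_{\mu\ge1}p^{-n\mu}<1$. ∎

Given $N=p^e$ with $e$ large, take $d=12$, $n=\lfloor(e-14)/170\rfloor$, and the matrices of Lemma 8. Then $\dim E_c=170n$. Choose $\Pi$ with zero operators so that $|G_c|=N$.

Put $K=\ker\partial$, so that $Z=\operatorname{im}\delta$, and put $\rho=n/96$. By Lemma 8, $\ker\delta$ consists of scalars, and $\|\delta W\|\le4\rho$ implies $\mu(W)<32\rho=n/3$. So (H) holds.

By (1), the support of a group element consists of the classes of the tuples
$$\sum_{j=0}^{12}M_ja\otimes\xi^j+a'\otimes\xi,$$
where $a$ and $a'$ are its two $a$-coordinates. These tuples have norm at most 14. So both groups are $k$-light for $k=\lfloor\rho/14\rfloor=\Omega(e)$. Lemmas 3, 5 and 6 prove Theorem 1. ∎

Grochow and Levet [9, §8] asked whether constant-dimensional WL identifies every coloured abelian group. It does not.

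**Corollary 9.** *There are elementary abelian $p$-groups of arbitrarily large order $N$, coloured with a bounded number of colours, whose WL dimension is $\Omega(\log_pN)$.*

*Proof.* In $E_c\oplus E_c$ consider the two summands, the diagonal, and the graphs of the 14 operators. Colour each vector by the set of these subspaces that contain it. A colour-preserving isomorphism would induce $E_0\cong E_1$, contrary to Lemma 3. The maps $f_\tau\oplus f_\tau$ form an atlas, and both structures are $\lfloor k/2\rfloor$-light. Apply Lemma 6. ∎

## 5. Commutators constrain supports

To iterate Lemma 7, we must show that all structures built by an algorithm remain $k$-light.

From now on assume that the $M_i$ commute. The operators $D_i=[M_i,\,\cdot\,]$ on $\operatorname{End}(A)$ then commute too. Define
$$\omega_{ij}(Y)=D_iY_j-D_jY_i,\qquad \operatorname{def}Y=\max_{i,j}\operatorname{rk}\omega_{ij}(Y).$$
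Take $Z=\{Y:\operatorname{def}Y=0\}$ and $K=Z^\perp$. Since $Z\supseteq\operatorname{im}\delta$, we have $K\subseteq\ker\partial$. The *defect* $\operatorname{def}Y$ depends only on $[Y]$. It is subadditive, and $\operatorname{def}Y\le4\|Y\|$.

For $u\ne v$ in $\{1,\dots,d\}$, let $X^{uv}(W)\in\mathcal X$ have $u$-th entry $[W,M_v]$, $v$-th entry $-[W,M_u]$, and all other entries zero. Then
$$\langle Y,X^{uv}(W)\rangle=\operatorname{tr}\big(\omega_{vu}(Y)\,W\big).\tag{4}$$
In particular, $X^{uv}(W)\in K$.

We now choose the padding. Let $\Pi^{\rm bot}=A^{d+1}$, with coordinates $z_0,\dots,z_d$, and let
$$\Pi^{\rm top}=\{(z^0,\dots,z^d)\in(\Pi^{\rm bot})^{d+1}: z^i_j=z^j_i\text{ for all }i,j\}.$$
Put $T_j(z^0,\dots,z^d)=z^j$ and $T_*=0$, and let all operators vanish on $\Pi^{\rm bot}$. Let $\Pi$ be the direct sum of this module and any module with zero operators.

**Lemma 10.** *Let $\operatorname{Aut}(G_c)$ act on a set of size at most $B$, and let $x$ be a point of that set. Every $[Y]\in\operatorname{supp}x$ satisfies $\operatorname{def}Y\le 2(\log_pB)/n$.*

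*Proof.* Fix $u\ne v$. For $P,Q\in\operatorname{End}(A)$ define linear maps $\hat Q:A\to A^{d+1}$ and $\check P:A^{d+1}\to A^d$ by
$$(\hat Qa)_i=QM_ia,\qquad (\check Pz)_u=Pz_v-M_vPz_0,\qquad(\check Pz)_v=-Pz_u+M_uPz_0.$$
The other coordinates of $\check Pz$ are zero. Define $\alpha_Q:E_c\to\Pi$ and $\beta_P:\Pi\to E_c$ on the top and bottom parts by
$$\alpha_Q(a;(b^j)_j)=(\hat QM_ja)_j,\qquad\alpha_Q(a;b)=\hat Qa,$$
$$\beta_P((z^j)_j)=(0;(\check Pz^j)_j),\qquad\beta_P(z)=(0;\check Pz).$$
Let $\beta_P$ vanish on the extra summand of $\Pi$.

The array $(QM_iM_ja)$ is symmetric, so $\alpha_Q$ is well defined. Both maps commute with $T_0,\dots,T_d$, and $\alpha_QT_*=0$. For $b^j=\check Pz^j$ we have
$$\sum_i(b^i_i-M_ib^0_i)=P(z^u_v-z^v_u)+M_vP(z^0_u-z^u_0)+M_uP(z^v_0-z^0_v)+[M_u,M_v]Pz^0_0=0.$$
So $T_*\beta_P=0$, and both maps are module homomorphisms.

Extend them by zero to endomorphisms of $E_c\oplus\Pi$. Then
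$$\alpha_Q\alpha_{Q'}=\beta_P\beta_{P'}=\alpha_Q\beta_P=0.$$
Thus $Q\mapsto1+\alpha_Q$ and $P\mapsto1+\beta_P$ give homomorphisms from the additive group $\operatorname{End}(A)$ to $\operatorname{Aut}(G_c)$. Since $\check P\hat Qa=X^{uv}(PQ)a$,
$$(1+\beta_P)(1+\alpha_Q)(1-\beta_P)(1-\alpha_Q)=1+\beta_P\alpha_Q=\gamma_{X^{uv}(PQ)}.\tag{5}$$

The matrices $P$ for which $1+\beta_P$ fixes $x$ form a subspace $\mathcal P$ of codimension at most $\log_pB$. Define $\mathcal Q$ likewise using $\alpha_Q$. By (5), $X^{uv}(PQ)$ fixes $x$ for all $P\in\mathcal P$ and $Q\in\mathcal Q$.

By (4), the bilinear form $(P,Q)\mapsto\operatorname{tr}(\omega_{vu}(Y)PQ)$ vanishes on $\mathcal P\times\mathcal Q$. Its rank is therefore at most $2\log_pB$. Its rank also equals that of the map $P\mapsto\omega_{vu}(Y)P$, which is $n\operatorname{rk}\omega_{vu}(Y)$. ∎

## 6. A filling inequality in the rank metric

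We now construct commuting matrices for which every class of small defect has a representative of small norm.

Fix $s\ge7$ and put $d=s^2$. For large $m$, choose distinct primes $m_1,\dots,m_d$ in $[m,2m]$, and put
$$n=\prod_im_i,\qquad \ell=\sum_im_i.$$
Note that $\ell\ge d\ge49$. Identify $A$ with the field $\mathbb F_{p^n}$, and identify each field element with multiplication by it. Let $A_i$ be the subfield of degree $m_i$, and choose $M_i$ with $A_i=F(M_i)$.

For $J\subseteq[d]$ we use the following notation.

- $A_J$ is the field generated by the $A_i$ with $i\in J$. It has degree $\prod_{i\in J}m_i$.
- $\Gamma_J=\prod_{i\in J}A_i^\times\le A^\times$. Its invariant subspaces in $A$ or $A\oplus A$ are the $A_J$-subspaces.
- $\mathcal E_J=\{W:D_iW=0\text{ for }i\in J\}$ is the algebra of $A_J$-linear maps. In particular $\mathcal E_{[d]}=A$.

All dimensions and ranks are over $F$.

### Three algebraic facts

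The commutative ring $\mathcal R=A\otimes_FA$ acts on $\operatorname{End}(A)$ by $(a\otimes b)W=aWb$, and it preserves each $\mathcal E_J$. We have $D_i=M_i\otimes1-1\otimes M_i$. Since finite fields are separable over $F$, both $\mathcal R$ and $A_i\otimes A_i$ are products of fields. An element of $A_i\otimes A_i$ is a sum of at most $m_i$ pure tensors, so it multiplies ranks by at most $m_i$.

**(F1)** *For $g\in\Gamma_J$ there are $u_i\in\mathcal R$, each multiplying ranks by at most $m_i$, such that $[g,W]=\sum_{i\in J}u_iD_iW$ for all $W$.*

Write $g=\prod g_i$, where $g_i$ is a polynomial in $M_i$. Then $g_i\otimes1-1\otimes g_i$ is divisible by $D_i$ in $A_i\otimes A_i$. By telescoping, $g\otimes1-1\otimes g$ is the sum of these differences, each multiplied by a pure tensor.

**(F2)** *There is $e_i\in A_i\otimes A_i$ such that $e_iD_i=D_i$, and $e_iW=0$ whenever $D_iW=0$.*

Take the idempotent that generates the ideal $(D_i)$.

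**(F3)** *Suppose $Y_j\in\mathcal E_I$ for $j\in J$, and $D_jY_{j'}=D_{j'}Y_j$ for all $j,j'\in J$. Then there are $W\in\mathcal E_I$ and $H_j\in\mathcal E_{I\cup J}$ with $Y_j=D_jW+H_j$ for all $j\in J$.*

Decompose $\mathcal E_I$ along the field factors of $\mathcal R$. On a factor where $D_{j'}\ne0$ for some $j'\in J$, take $W=D_{j'}^{-1}Y_{j'}$ and $H_j=0$. On the other factors take $W=0$ and $H_j=Y_j$.

### Almost invariant subspaces

**Lemma 11.** *Let a finite group $\Gamma$ act linearly on a finite vector space. For every subspace $L$ and every real $\theta$ there is an invariant subspace $U$ with*
$$\dim(U\cap L)-\theta\dim U\ \ge\ \mathbb E_{g\in\Gamma}\dim(L\cap gL)-\theta\dim L.$$

*Proof.* The function $\phi(U)=\mathbb E_g\dim(U\cap gL)-\theta\dim U$ is $\Gamma$-invariant, and
$$\phi(U+U')+\phi(U\cap U')\ge\phi(U)+\phi(U').$$
So its maximizers are closed under sums. The largest maximizer $U$ is therefore invariant, and the claim is the inequality $\phi(U)\ge\phi(L)$. ∎

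**Lemma 12.**

(a) *If $\operatorname{rk}D_iW\le r$ for all $i\in J$, then $\operatorname{rk}(W-W')\le2\ell r$ for some $W'\in\mathcal E_J$.*

(b) *For every subspace $L\le A$ there is $g\in\Gamma_{[d]}$ with $\dim(L\cap gL)\le(\dim L)^2/n$.*

*Proof.* (a) Let $\Gamma_J$ act diagonally on $A\oplus A$, and let $L$ be the graph of $W$. By (F1),
$$\dim(L\cap gL)=n-\operatorname{rk}[g,W]\ge n-\ell r.$$
Lemma 11 with $\theta=1/2$ gives an $A_J$-subspace $U$ with $2\dim(U\cap L)-\dim U\ge n-2\ell r$.

Put $U_0=U\cap(0\oplus A)$. Since $U_0\cap L=0$, we have $\dim U_0\le\dim U-\dim(U\cap L)$. An $A_J$-complement $U_1$ of $U_0$ in $U$ is the graph of a partial $A_J$-linear map. Extend this map to $W'\in\mathcal E_J$. Then
$$\dim\ker(W-W')\ge\dim(U_1\cap L)\ge\dim(U\cap L)-\dim U_0\ge n-2\ell r.$$

(b) Apply Lemma 11 with $\theta=(\dim L)/n$. The only invariant subspaces are $0$ and $A$, and for both the left side is zero. ∎

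### Filling one block at a time

The next lemma is the main step. It makes a tuple linear over a larger field, at a cost that does not grow with the degree $\nu$ of the extension. The idea is to splice the tuple with a conjugate whose defects lie in an almost disjoint subspace.

**Lemma 13.** *Let $I,J\subseteq[d]$ be disjoint, and put $\nu=\dim A_J$. Suppose $Y\in\mathcal E_I^{\,d}$, $\operatorname{def}Y\le r$, and $d^4\nu^2r\le n$. Then*
$$Y=Y'+\delta W+R,\qquad\text{where } Y'\in\mathcal E_{I\cup J}^{\,d}\ \text{ and }\ \|R\|\le10\ell^3r.$$

*Proof.* Write $\omega_{ij}=\omega_{ij}(Y)$.

*Entries in $J$.* Let $L$ be the $A_J$-span of the images of all the $\omega_{ij}$. These images are $A_I$-subspaces, so $L$ is an $A_{I\cup J}$-subspace. Its dimension is at most $d^2\nu r$. By Lemma 12(b), there is $g\in\Gamma_{[d]}$ with
$$\dim(L\cap gL)\le d^4\nu^2r^2/n\le r.$$
Choose an $A_{I\cup J}$-basis of $A$ that contains bases of $L\cap gL$, $L$ and $gL$. It gives projections $\pi_0,\pi_1,\pi_2\in\mathcal E_{I\cup J}$ with
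$$\pi_0+\pi_1+\pi_2=1,\qquad\operatorname{rk}\pi_0\le r,\qquad\pi_1L=0,\qquad\pi_2\,gL=0.$$

For $j\in J$ put $\tilde Y_j=\pi_1Y_j+\pi_2\,gY_jg^{-1}\in\mathcal E_I$. For $j,j'\in J$,
$$D_j\tilde Y_{j'}-D_{j'}\tilde Y_j=\pi_1\omega_{jj'}+\pi_2\,g\,\omega_{jj'}g^{-1}=0.$$
By (F3), $\tilde Y_j=D_jW_1+H_j$ with $W_1\in\mathcal E_I$ and $H_j\in\mathcal E_{I\cup J}$.

We now compare $Y_j$ with $\tilde Y_j$. We have
$$Y_j-\tilde Y_j=\pi_0Y_j-\pi_2[g,Y_j]g^{-1},$$
and (F1) gives
$$[g,Y_j]=\sum_{i=1}^du_iD_iY_j=D_j\sum_iu_iY_i+\sum_iu_i\omega_{ij}.$$
Therefore $Y_j=H_j+D_jW+R_j$ for $j\in J$, where
$$W=W_1-\pi_2\Big(\sum_iu_iY_i\Big)g^{-1}\in\mathcal E_I,\qquad R_j=\pi_0Y_j-\pi_2\Big(\sum_iu_i\omega_{ij}\Big)g^{-1}.$$
Here $\operatorname{rk}R_j\le r+\ell r\le2\ell r$. Put $Y'_j=H_j$.

*Entries outside $J$.* For $i\notin J$ put $Y_i^\circ=Y_i-D_iW\in\mathcal E_I$. For $j\in J$,
$$D_jY_i^\circ-D_iH_j=\omega_{ji}+D_iR_j,$$
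and the right side has rank at most $5\ell r$. Apply $e_j$ from (F2). It fixes $D_jY_i^\circ$ and kills $D_iH_j$. Hence $\operatorname{rk}D_jY^\circ_i\le5\ell^2r$ for $j\in J$.

For $j\in I$ we have $D_jY_i^\circ=0$. So Lemma 12(a), applied to $I\cup J$, gives $Y_i^\circ=Y_i'+R_i$ with $Y'_i\in\mathcal E_{I\cup J}$ and $\operatorname{rk}R_i\le10\ell^3r$. ∎

**Proposition 14.** *If $\operatorname{def}Y\le r\le n/\ell^{6s}$, then $[Y]$ has a representative of norm at most $\ell^{4s}r$. Moreover, (H) holds with $\rho=n/\ell^{2s}$.*

*Proof.* Split $[d]$ into $s$ blocks of size $s$. Apply Lemma 13 to the blocks in turn, with $I$ the union of the earlier blocks, replacing $Y$ by $Y'$ each time.

Each application multiplies the bound on the defect by at most $1+40\ell^3\le\ell^4$. After $t<s$ applications the defect is thus at most $\ell^{4t}r$. Since $\nu\le\ell^s$ and $d\le\ell$,
$$d^4\nu^2\,\ell^{4t}r\le\ell^{6s}r\le n,$$
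so the next application is allowed.

The final tuple lies in $\mathcal E_{[d]}^{\,d}\subseteq Z$. Hence $[Y]$ is represented by the sum of the remainders, whose norm is at most
$$\sum_{t<s}10\ell^{3+4t}r\le\ell^{4s}r.$$

For (H), first note that $\ker\delta=A$ is a field. Let $Y\in Z$ with $\|Y\|\le4\rho$. By (F3), $Y_i=D_iW+H_i$ with $H_i\in A$. By (F2), $H_i=(1-e_i)Y_i$, which has rank at most $4\ell\rho<n$. So $H_i=0$ and $Y=\delta W$. By Lemma 12(a), subtracting an element of $A$ from $W$ makes its rank at most $8\ell\rho<n/3$. ∎

## 7. Proof of Theorem 2

Choose $s\ge7$ with $6/s<\varepsilon$. Use the matrices of Section 6, with $K$ and $\Pi$ as in Section 5. Then $q=s^2+2$. Implied constants below depend only on $p$ and $\varepsilon$.

Without the extra summand of $\Pi$, the module $E_c\oplus\Pi$ has dimension $hn$, where $h$ depends only on $d$. Given a large $N=p^e$, take the largest $m$ with $h(2m)^d+q\le e$. Choose the extra summand so that $|G_c|=N$. Then
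$$n=\Theta(\log N),\qquad \ell=O(n^{1/s^2}).$$
Put $\rho=n/\ell^{2s}$, which is at least 2 for large $N$. By Proposition 14, (H) holds. By Lemma 3, $G_0\not\cong G_1$.

Consider a choiceless algorithm of width $k$ whose runs on $(G_0,G_0)$ and $(G_0,G_1)$ both have cost at most $N^{(\log N)^{1-\varepsilon}}$. Let $B$ be the largest size of a structure in either run. In each run, let the automorphism group of the second input group act on the input, fixing the first group pointwise. This action induces an action by automorphisms on every structure of the run.

By Lemma 10 and subadditivity, every class in the support of a $k$-tuple of any of these structures has defect at most
$$\frac{2k\log_pB}{n}\le\frac{2(\log N)^{1-\varepsilon}\log_pN}{n}=O(n^{1-\varepsilon}).$$
Since $n/\ell^{6s}=\Omega(n^{1-6/s})$, this is at most $n/\ell^{6s}$ for large $N$. By Proposition 14, each such class has a representative of norm at most $\rho$. So every structure in both runs is $k$-light.

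Lemma 5, together with the identity map on the first group, gives an atlas between the two inputs. Suppose inductively that the two runs have taken the same steps so far, and that corresponding structures are joined by atlases. By Lemma 6, corresponding structures have the same $\mathsf C^k$-theories. The algorithm therefore takes the same next action in both runs. If this action is a step, Lemma 7 gives an atlas between the results.

The two runs thus take the same actions throughout and give the same answer. ∎

I do not know whether the $\varepsilon$ in Theorem 2 can be removed. Theorem 1 shows that it can for the Weisfeiler–Leman algorithm.
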